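\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\su}{\operatorname{SU}_2}
\newcommand{\mo}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Knot state asymptotics by residues\\
A short proof of the Witten conjecture for the fillings of the
figure eight knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Charles and March\'e on the Witten
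asymptotic expansion conjecture for Dehn fillings of the figure eight knot.
By the residue theorem, each coordinate of the knot state is exactly a sum
of two integrals over the real line. One carries the abelian
representations. The other has a real phase and carries the irreducible
ones. Poisson summation and ordinary stationary phase then give the
theorem. The argument yields the expansion to all orders, for every
non-zero slope.
\end{abstract}

\section{Introduction}

Let $Z_k(M)$ be the Witten--Reshetikhin--Turaev invariant of a closed
oriented $3$-manifold $M$ for the group $\su$ \cite{witten,rt}, normalized
by $Z_k(S^3)=\sqrt{2/k}\,\sin(\pi/k)$. Witten predicted that for large $k$
it is a sum of contributions indexed by the space $\mo(M)$ of conjugacy
classes of representations $\rho:\pi_1(M)\to\su$. The contribution of
$\rho$ should oscillate according to the Chern--Simons invariant
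$\CS(\rho)\in U(1)$, and its amplitude should be given by the adjoint
Reidemeister torsion $\T(\rho)$. We prove the following.

\begin{theo}\label{theo:main}
Let $p,q$ be coprime integers with $p\neq0$, and let $M$ be the Dehn
filling of slope $p/q$ of the figure eight knot. Then $\mo(M)$ is finite,
$H^1(M,\Ad_\rho)=0$ for every irreducible $\rho\in\mo(M)$, and
$$Z_k(M)=\sum_{\rho\in\mo(M)}e^{i\pi m(\rho)/4}\,k^{d(\rho)}A_k(\rho)
\CS(\rho)^k+O(k^{-\infty}).$$
Here $m(\rho)$ is an integer, $A_k(\rho)$ has an asymptotic expansion
$a_0(\rho)+a_1(\rho)k^{-1}+\cdots$, and
$$\bigl(d(\rho),a_0(\rho)\bigr)=\begin{cases}
\bigl(0,\ 2^{-1}\T(\rho)^{1/2}\bigr)&\text{for $\rho$ irreducible,}\\
\bigl(-\frac12,\ 2^{-1/2}\T(\rho)^{1/2}\bigr)
 &\text{for $\rho$ abelian and not central,}\\
\bigl(-\frac32,\ 2^{1/2}\pi|p|^{-3/2}\bigr)&\text{for $\rho$ central.}
\end{cases}$$
\end{theo}

The main theorem of Charles and March\'e \cite{cm2} is this formula with
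remainder $O(k^{-1})$, under the assumptions that $4$ does not divide $p$
and that the groups $H^1(M,\Ad_\rho)$ vanish. They conjectured that the
second assumption always holds. It was known for all but finitely many
slopes, even for $\operatorname{SL}_2(\C)$, see \cite{mm,dks}.

Earlier results concerned lens spaces, torus bundles and Seifert manifolds
\cite{je,ro,lz,hikami}. For the hyperbolic fillings of the figure eight
knot, the only proof we know is that of \cite{cm1,cm2}. It realizes the
knot state as a holomorphic section and turns a $q$-difference equation
into an equation involving Toeplitz operators, which is solved microlocally.
A transport equation identifies the symbol with the torsion. A
normalizing sequence is left undetermined, and is found from symmetries and
from Hikami's proof of the conjecture for $\Sigma(2,3,7)$.

We use none of these steps. Set $h=2\pi/k$, and let $f_n$ be the $n$-th
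colored Jones polynomial, evaluated and normalized as in \eqref{eq:habiro}.
Our starting point is the identity
\begin{equation}\label{eq:exact}
f_n=\frac1h\int_\R\frac{g_\theta(s)\,ds}{2\cosh(\pi s/h)}
-\frac{(-1)^n}{h}\int_\R g_{\theta+\pi}(s)\,ds,
\qquad\theta=nh\in[0,\pi],
\end{equation}
where $g_\theta$ is a quotient of two quantum dilogarithms. The usual sum
for $f_n$ has exponentially large terms which cancel each other. In
contrast, $g_\theta$ has \emph{modulus one} on the real line, so the
cancellation has already taken place in \eqref{eq:exact}. The first
integral is expanded by shifting its contour by $ih$. The second one has a
real phase, whose stationary points are the irreducible
$\su$-representations of the knot group.

The closest earlier work is that of Andersen and Hansen \cite{ah}.
Following Kashaev \cite{kashaev}, they used residues and Faddeev's quantum
dilogarithm to write $Z_k(M)$ as a double contour integral. They located
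the critical points corresponding to $\su$-representations and identified
the critical values with Chern--Simons invariants, but the reduction of the
integral to these points remained conjectural. Our second contour passes
through their critical points. The integral along it is a form of the state
integral of Hikami and Andersen--Kashaev \cite{hikami0,ak}. State integrals
attached to the trivial connection, and conjectural exact formulas for the
colored Jones polynomial, appear in \cite{ggmw}. Poisson summation is a
standard tool in this subject; it was applied to the same manifolds at
another root of unity in \cite{ohtsuki,wy}. What we add is the identity
\eqref{eq:exact}, the estimates that follow from it, and the argument of
Section \ref{sec:slopes}.

Apart from textbook analysis, we quote only classical closed formulas:
those of Habiro and Jeffrey, recalled in Section \ref{sec:state}, and those
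of Riley, Kirk--Klassen, Milnor and Porti, recalled in Section
\ref{sec:top}. None of them involves a large $k$ limit. In Section
\ref{sec:witten} we state the asymptotics of the knot state and deduce
Theorem \ref{theo:main}. Section \ref{sec:eight} proves \eqref{eq:exact}
and these asymptotics, and closes with the proof that all slopes are
regular.

\section{Knot state and surgery}\label{sec:state}

Let $E$ be the exterior of the figure eight knot, with meridian $\mu$ and
longitude $\lambda$. The manifold $M$ is the union of $E$ and a solid torus
in which $p\mu+q\lambda$ bounds a disc. If $q=0$, then $M=S^3$ and the
theorem is clear, so we assume $q>0$. Throughout, $h=2\pi/k$, and
$\theta=nh$ in any formula involving an integer color $n$.

\subsection{Colored Jones polynomial}

For $n\in\Z$, define the finite sum
\begin{equation}\label{eq:habiro}
f_n=2\sin\frac\theta2\;\sum_{m\geq0}\ \prod_{j=1}^m
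\bigl(2\cos\theta-2\cos jh\bigr).
\end{equation}
Clearly $f_{-n}=f_{n+k}=-f_n$. By the formula of Habiro and L\^e (see
\cite{masbaum}), for $0<n<k$ the sum over $m$ is the value at $e^{ih}$ of
the $n$-th colored Jones polynomial, normalized to be $1$ for the unknot.
Hence the vector that the TQFT \cite{bhmv} assigns to $E$, called the knot
state, has coordinates $f_n/\sqrt{2k}$, $0<n<k$, in the standard
orthonormal basis.

\subsection{Surgery formula}

The vector assigned to the solid torus is the image of the first basis
vector by an element of $\operatorname{SL}_2(\Z)$ with first column
$(p,q)$. By Jeffrey's formula for this action \cite[Section 2]{je}, its
$n$-th coordinate is
$$\overline{\omega}_k\sqrt{\frac2{kq}}
\sum_{\substack{\ell\bmod 2kq\\ \ell\equiv n\bmod 2k}}
e^{i\pi p\ell^2/2kq}\sin\frac{\pi\ell}{kq},
\qquad\omega_k=e^{i\pi(m_0/4+r_0/k)},$$
where $m_0\in\Z$ and $r_0\in\mathbb Q$ do not depend on $k$ or $n$. The
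framing anomaly only changes $m_0$ and $r_0$. The Hermitian product of the
two vectors is
\begin{equation}\label{eq:surgery}
Z_k(M)=\frac{\omega_k}{2k\sqrt q}\sum_{n\bmod 2kq}
f_n\,\sin\frac{\theta}{2q}\;e^{-ip\theta^2/4qh}.
\end{equation}
Here we used that the summand is even in $n$ and vanishes on $k\Z$.

Our sign conventions for $Z_k$ and $\CS$ give the abelian representations
the invariants $e^{2i\pi q\nu^2/p}$, $\nu\in\Z$, as in \cite{cm2}. The
opposite orientation of $M$ conjugates both $Z_k$ and $\CS$.

\section{Topological invariants}\label{sec:top}

\subsection{Representation spaces}\label{sec:rep}

We identify $U(1)$ with the diagonal subgroup of $\su$, and set
$$c(\theta,s)=2\cosh s+2\cos\theta,\qquad
L(\theta,s)=-\frac{e^{i\theta}+e^{-s}}{1+e^{i\theta-s}}.$$
The curve $\cC=\{c=1\}\subset\R^2$ consists of one smooth oval around each
point $((2j+1)\pi,0)$, $j\in\Z$. In these coordinates, Riley's description
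of the representations of $\pi_1(E)$ reads as follows (\cite{riley}, see
also \cite{kk1,ah}; Riley's parameter is $u=-1-e^{-s}$). The irreducible
classes in $\mo(E)$ form a smooth family $\rho_{\theta,s}$,
$(\theta,s)\in\cC$, such that
\begin{itemize}
\item[-] the pair $(\rho_{\theta,s}(\mu),\rho_{\theta,s}(\lambda))$ is
conjugate to $(e^{i\theta/2},L(\theta,s))$;
\item[-] $\rho_{\theta,s}=\rho_{\theta',s'}$ if and only if $s'=s$ and
$\theta'\equiv\pm\theta\bmod4\pi$.
\end{itemize}

A representation $\rho$ extends to $M$ exactly when
$(\rho(\mu),\rho(\lambda))$ is conjugate to $(X^q,X^{-p})$ for some
$X\in U(1)$. The number $X$ is the holonomy of the core of the solid torus,
and is unique up to inversion. If $\rho$ is irreducible, then $X\neq\pm1$,
so we can normalize $X=e^{i\theta/2q}$ with $0<\theta<2\pi q$. Thus the
irreducible part of $\mo(M)$ is in bijection with
$$\cC_{p/q}=\bigl\{(\theta,s)\in\cC:\ 0<\theta<2\pi q,\
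L(\theta,s)=e^{-ip\theta/2q}\bigr\}.$$
The abelian part consists of the representations $\rho_\nu$,
$\nu\in\Z/p\Z$, for which $X=e^{i\theta_\nu/2q}$ with
$\theta_\nu=4\pi q\nu/p$. The only identifications are
$\rho_\nu=\rho_{-\nu}$, and $\rho_\nu$ is central if and only if
$2\nu\equiv0\bmod p$.

\subsection{Generating functions}

Let $\|\theta\|$ be the distance from $\theta$ to $2\pi\Z$, and define
\begin{gather*}
\Psi_\pm(\theta,s)=\pm\pi\|\theta\|+\int_0^s\log c(\theta,\sigma)\,d\sigma,\\
U_\pm=\bigl\{(\theta,s):\ \tfrac12<c(\theta,s)<\tfrac32,\
\pm s>-\tfrac12\bigr\}.
\end{gather*}
The open sets $U_\pm$ cover $\cC$. The functions $\Psi_\pm$ are continuous
on $\R^2$, even and $2\pi$-periodic in $\theta$, and
$\Psi_-(\theta,s)=-\Psi_+(\theta,-s)$.

\begin{lem}\label{lem:psi}
The function $\Psi_\pm$ is smooth on $U_\pm$, where
$\partial_s\Psi_\pm=\log c$ and $e^{-i\partial_\theta\Psi_\pm}=L$. On
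$\cC\cap U_\pm$, its Hessian in the coordinates $(\theta,s)$ is
$$\Psi_\pm''=\begin{pmatrix}-2\sinh s&-2\sin\theta\\
-2\sin\theta&2\sinh s\end{pmatrix},\qquad
\det\Psi_\pm''=-(1-4\cos\theta).$$
\end{lem}

\begin{proof}
Since $L(\theta,-s)=L(\theta,s)^{-1}$, it suffices to treat $\Psi_+$. On
the strip $0<\theta<2\pi$ minus the half-line $\{\theta=\pi,\ s\leq0\}$ we
have
\begin{equation}\label{eq:dilog}
\Psi_+=\frac{s^2-(\theta-\pi)^2}2+\frac{2\pi^2}3+2\re\Li(-e^{i\theta-s}).
\end{equation}
Indeed, for $\theta\neq\pi$ both sides have $s$-derivative $\log c$, and
they agree at $s=0$ because $2\re\Li(e^{ix})=\pi^2/3-\pi|x|+x^2/2$ for
$|x|\leq\pi$. The case $\theta=\pi$ follows by continuity. The translates
of this slit strip cover $U_+$, since $c(0,s)\geq4$, and since
$c(\pi,s)>\frac12$ forces $|s|>\log2>\frac12$. So $\Psi_+$ is smooth and
harmonic on $U_+$. Formula \eqref{eq:dilog} gives
$\partial_\theta\Psi_+=\pi-\theta+2\arg(1+e^{i\theta-s})$, whence
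$e^{-i\partial_\theta\Psi_+}=L$. The Hessian is obtained from
$\partial_s\Psi_+=\log c$ and harmonicity. Finally, on $\cC$,
$$4\sinh^2s+4\sin^2\theta=c\cdot(2\cosh s-2\cos\theta)=1-4\cos\theta.$$
\end{proof}

\subsection{Chern--Simons invariants}

Let $\rho\in\mo(E)$, and choose $\alpha,\beta\in\R$ such that
$(\rho(\mu),\rho(\lambda))$ is conjugate to
$(e^{2i\pi\alpha},e^{2i\pi\beta})$. Represent $\rho$ by a flat connection
which, near the boundary, is the constant diagonal connection determined by
$(\alpha,\beta)$. Its Chern--Simons integral
$\cs(\rho,\alpha,\beta)\in\R/\Z$ has the following properties, due to Kirk
and Klassen \cite{kk1}, \cite[Section 2]{kk2}.
\begin{enumerate}
\item[(i)] $\cs(\rho,\alpha,\beta-1)=\cs(\rho,\alpha,\beta)+\alpha$.
\item[(ii)] Along a smooth path, $d\cs=\alpha\,d\beta-\beta\,d\alpha$. For
the trivial representation, $\cs(1,0,0)=0$.
\item[(iii)] If $p\alpha+q\beta=0$, the extension of $\rho$ to the filling
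of slope $p/q$ has invariant $\CS(\rho)=e^{2i\pi\cs(\rho,\alpha,\beta)}$.
\item[(iv)] The filling of slope $0$ is a torus bundle, and its two
irreducible representations have invariants $e^{2i\pi/5}$ and
$e^{-2i\pi/5}$.
\end{enumerate}
By (ii), $\cs(\rho,\alpha,0)=0$ for abelian $\rho$. So (i) and (iii), with
$(\alpha,\beta)=(q\nu/p,-\nu)$, give
\begin{equation}\label{eq:csab}
\CS(\rho_\nu)=e^{2i\pi q\nu^2/p}.
\end{equation}

\begin{lem}\label{lem:cs}
Let $\nu\in\Z$ and $\Psi=\Psi_\pm+2\pi\nu\theta$. At a point of
$\cC\cap U_\pm$, put $\alpha=\theta/4\pi$ and
$\beta=-\partial_\theta\Psi/2\pi$. Then
$$\cs(\rho_{\theta,s},\alpha,\beta)=\frac{\Psi(\theta,s)}{4\pi^2}
+\alpha\beta\mod\Z.$$
\end{lem}

\begin{proof}
The left side is defined by Lemma \ref{lem:psi}. Increasing $\nu$ by $1$
adds $\alpha$ to both sides. On $U_+\cap U_-$, the difference
$\Psi_+-\Psi_-$ is locally $2\pi\theta$ or $-2\pi\theta$, up to a constant
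in $4\pi^2\Z$. So the left side minus the right side is a well-defined
function $\gamma:\cC\to\R/\Z$. Along $\cC$ we have $\partial_s\Psi=0$,
hence $d\Psi/4\pi^2=-2\beta\,d\alpha$. By (ii), $\gamma$ is constant on
each oval.

Let $\phi=(1+\sqrt5)/2$. Each oval contains the two points
$((2j+1)\pi,\pm2\log\phi)$, at which we take $\Psi=\Psi_\pm$. There
$\beta=0$ by symmetry, and \eqref{eq:dilog} together with Landen's value
$\Li(\phi^{-2})=\pi^2/15-\log^2\phi$ gives $\Psi_\pm/4\pi^2=\pm\frac15$. By
(iii) and (iv), translation by $\gamma$ therefore preserves the subset
$\{\frac15,-\frac15\}$ of $\R/\Z$. This forces $\gamma=0$.
\end{proof}

\subsection{Reidemeister torsion}

The torsion is normalized as in \cite[Section 3.3]{cm2}. For a non-central
abelian representation, $\Ad_{\rho_\nu}=\R\oplus\C$. The first summand
contributes $1/|H_1(M,\Z)|$. The second is computed from the Alexander
polynomial $3-t-t^{-1}$ by Milnor's theorem \cite{milnor} and the gluing
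formula. The result is
\begin{equation}\label{eq:torab}
\T(\rho_\nu)=\frac1{|p|}\left(
\frac{4\sin(\theta_\nu/2)\sin(\theta_\nu/2q)}{3-2\cos\theta_\nu}\right)^2.
\end{equation}

For $\rho=\rho_{\theta,s}$ we use the results of Porti \cite{porti}, see
also \cite{dubois}. The space $H^1(E,\Ad_\rho)$ is the tangent line to
$\cC$, and the torsion of $E$ relative to the longitude has absolute value
$1/(1-4\cos\theta)$. (Porti's convention is the inverse of ours.) If $\rho$
extends to $M$ and $p\,d\alpha+q\,d\beta$ is not zero on the tangent line,
then the Mayer--Vietoris sequence gives $H^*(M,\Ad_\rho)=0$ and the surgery
formula
$$\T(\rho)=\frac{|X-X^{-1}|^2}{1-4\cos\theta}
\left|\frac{d\beta}{p\,d\alpha+q\,d\beta}\right|.$$
By Lemma \ref{lem:psi}, on the tangent vector $(2\sinh s,2\sin\theta)$ we
have $2\pi\,d\alpha=\sinh s$ and $2\pi\,d\beta=1-4\cos\theta$. Hence, for
$(\theta,s)\in\cC_{p/q}$,
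\begin{equation}\label{eq:torirr}
\T(\rho_{\theta,s})=\frac{4\sin^2(\theta/2q)}{|D|},\qquad
D=p\sinh s+q(1-4\cos\theta),
\end{equation}
provided that $D\neq0$. This condition is the cohomological assumption of
\cite{cm2}. Proposition \ref{prop:slopes}, whose proof is independent of
the analysis below, shows that it always holds.

\section{The Witten conjecture}\label{sec:witten}

\subsection{Knot state asymptotics}

The following theorem is proved in Section \ref{sec:eight}.

\begin{theo}\label{theo:state}
There are smooth functions $b_0(\theta,h)$ and $b_\pm(\theta,s,h)$, odd and
$2\pi$-antiperiodic in $\theta$, such that uniformly in $n\in\Z$,
\begin{equation}\label{eq:state}
f_n=b_0(\theta,h)+\frac1h\sum_\pm\int_\R
b_\pm(\theta,s,h)\,e^{i\Psi_\pm(\theta,s)/h}\,ds+O(h^\infty).
\end{equation}
Moreover,
\begin{itemize}
\item[-] $b_0(\theta,h)=2\sin(\theta/2)/(3-2\cos\theta)+O(h^2)$;
\item[-] $b_\pm(\cdot,\cdot,h)$ is supported in a fixed closed subset of
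$\R^2$ contained in $U_\pm$;
\item[-] for $h=0$, one has $b_++b_-=-\sgn\sin(\theta/2)$ on $\cC$.
\end{itemize}
\end{theo}

\subsection{Stationary phase for sums}

Write $x=(\theta,y)\in\R\times\R^{r-1}$, where $r=1$ or $2$. Let $u(x,h)$
be smooth and supported in a fixed compact set $K$, and let $\varphi$ be
real and smooth near $K$. Suppose that the critical points in $K$ of the
functions $\varphi_\nu=\varphi+2\pi\nu\theta$, $\nu\in\Z$, are
non-degenerate. Then
\begin{multline}\label{eq:sp}
\sum_{n\in\Z}\int u(nh,y,h)\,e^{i\varphi(nh,y)/h}dy
=\frac1h\sum_{\nu\in\Z}\int u\,e^{i\varphi_\nu/h}dx\\
=\frac{(2\pi h)^{r/2}}h\sum_{\nu,\,x:\ d\varphi_\nu(x)=0}
\frac{e^{\frac{i\pi}4\sgn\varphi''(x)}}{|\det\varphi''(x)|^{1/2}}\,
e^{i\varphi_\nu(x)/h}\,w_x(h)+O(h^\infty),
\end{multline}
where $w_x(h)$ has an asymptotic expansion in powers of $h$ with constant
term $u(x,0)$. The first equality is Poisson's formula. For large $|\nu|$
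we have $|\partial_\theta\varphi_\nu|\geq|\nu|$ on $K$, so integration by
parts bounds the $\nu$-th integral by $O((h/|\nu|)^N)$ for every $N$. The
stationary phase lemma \cite[Section 7.7]{hormander} applies to the
finitely many remaining integrals.

\subsection{Proof of the conjecture for Dehn fillings}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We insert \eqref{eq:state} into \eqref{eq:surgery} and treat the terms
$b_0$ and $b_\pm$ separately. The factor $\omega_k$ only affects $m(\rho)$
and the coefficients $a_j(\rho)$ with $j\geq1$.

\medskip\noindent\emph{Abelian representations.}
Choose $\xi\in C_c^\infty(\R)$ whose translates by $4\pi q\Z$ sum to $1$,
which equals $1$ near $\theta_\nu$ for $0\leq\nu<|p|$ and $0$ near the
other $\theta_\nu$. Multiplying the summand by $\xi(\theta)$ turns the sum
modulo $2kq$ into a sum over $\Z$. Apply \eqref{eq:sp} with $r=1$,
$\varphi=-p\theta^2/4q$ and $u=\xi\,b_0\sin(\theta/2q)$. The critical point
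of $\varphi_\nu$ is $\theta_\nu$, and the critical value is
$4\pi^2q\nu^2/p$. By \eqref{eq:csab}, the contribution of $b_0$ to $Z_k(M)$
is
$$\frac{\omega_k\,e^{-\frac{i\pi}4\sgn p}}{\sqrt{2k|p|}}
\sum_{\nu=0}^{|p|-1}\CS(\rho_\nu)^k\,w_{\theta_\nu}(h)+O(h^\infty).$$
If $\rho_\nu$ is not central, it occurs twice in this sum. Both times
$w_{\theta_\nu}$ has the same constant term, which is
$\pm\frac12(|p|\,\T(\rho_\nu))^{1/2}$ by \eqref{eq:torab}. This gives
$d=-\frac12$ and $a_0=2^{-1/2}\T(\rho_\nu)^{1/2}$.

If $\rho_\nu$ is central, it occurs once, and $\theta_\nu\in2\pi q\Z$. At
this point $u=O(h^2)$ and $\partial_\theta^2u=\pm1/q+O(h)$. The phase being
quadratic,
$$w_{\theta_\nu}(h)=u+\frac{ih}{2\varphi''}\,\partial_\theta^2u+O(h^2)
=\mp\frac{ih}p+O(h^2).$$
This gives $d=-\frac32$ and $a_0=2^{1/2}\pi|p|^{-3/2}$.

\medskip\noindent\emph{Irreducible representations.}
The terms coming from $b_\pm$ are even in $n$ and vanish for $\theta$ near
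$2\pi\Z$. Their sum modulo $2kq$ is thus twice their sum over $0<n<kq$.
Apply \eqref{eq:sp} with $r=2$, $\varphi=\Psi_\pm-p\theta^2/4q$, and
$u=b_\pm\sin(\theta/2q)$ restricted to $0<\theta<2\pi q$.

By Lemma \ref{lem:psi}, a point of $U_\pm$ with $0<\theta<2\pi q$ is
critical for some $\varphi_\nu$ if and only if $c=1$ and
$L=e^{-ip\theta/2q}$, that is, if and only if it lies in $\cC_{p/q}$. The
integer $\nu$ is then unique. The Hessian $\varphi''$ does not depend on
the sign $\pm$, and
$$\det\varphi''=-(1-4\cos\theta)-\frac pq\sinh s=-\frac Dq.$$
This is not zero by Proposition \ref{prop:slopes}. In particular the
compact set $\cC_{p/q}$ is discrete, so $\mo(M)$ is finite.

In the notation of Lemma \ref{lem:cs}, the equation
$\partial_\theta\varphi_\nu=0$ says that $p\alpha+q\beta=0$. So the
critical value is $\Psi+4\pi^2\alpha\beta$, and that lemma together with
(iii) gives $e^{i\varphi_\nu/h}=\CS(\rho_{\theta,s})^k$. Adding the two
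signs, the coefficient of $\CS(\rho_{\theta,s})^k$ has an expansion in
powers of $h$ with leading term
$$\frac{\omega_k}{k\sqrt q}\cdot\frac{2\pi}h\cdot
\frac{e^{\frac{i\pi}4\sgn\varphi''}}{|D/q|^{1/2}}\,
(b_++b_-)\big|_{h=0}\,\sin\frac\theta{2q}
=\pm\,\omega_k\,e^{\frac{i\pi}4\sgn\varphi''}\,
\frac{\T(\rho_{\theta,s})^{1/2}}2,$$
by \eqref{eq:torirr}. This gives $d=0$ and $a_0=2^{-1}\T^{1/2}$.
\end{proof}

\section{The figure eight knot state}\label{sec:eight}

We now prove Theorem \ref{theo:state}. We may assume $h\leq1/20$.

\subsection{The quantum dilogarithm}

Let $\Lambda(z)=\int_\pi^z\log(2\sin(\zeta/2))\,d\zeta$. This function is
holomorphic on the strip $0<\re z<2\pi$ and continuous on its closure. It
satisfies $\Lambda(\bar z)=\overline{\Lambda(z)}$ and, as one checks by
differentiating,
\begin{equation}\label{eq:Lambda}
\Lambda(z)=-\tfrac i4(z-\pi)^2+i\Li(e^{iz})+\tfrac{i\pi^2}{12}
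\qquad\text{for }\im z\geq0.
\end{equation}
Let $\kappa(t)=\pi/(2\cosh^2\pi t)$, an even probability density. On the
closed strip, define
$$S(z)=\exp\Bigl(\frac1h\int_\R\Lambda(z+iht)\,\kappa(t)\,dt\Bigr).$$
Up to elementary factors and a change of variable, this is Faddeev's
quantum dilogarithm \cite{faddeev}, in a form close to that of Woronowicz
\cite{woronowicz}. The next lemma is classical; we include its short proof.

\begin{lem}\label{lem:S}
The function $S$ extends meromorphically to $\C$, with no pole in
$\re z\geq0$ and no zero in $\re z\leq2\pi$. It satisfies
\begin{enumerate}
\item[(a)] $S(z+h/2)=2\sin(z/2)\,S(z-h/2)$;
\item[(b)] $S(z+2\pi)=2\cos(\pi z/h)\,S(z)$;
\item[(c)] for fixed $h$, $|S(x+iy)|\sim e^{(x-\pi)|y|/2h}$ as
$|y|\to\infty$, uniformly for bounded $x$.
\end{enumerate}
\end{lem}

\begin{proof}
For $h/2<\re z<2\pi-h/2$, the definition can be written as
$$\log S(z\pm h/2)=\frac\pi{2ih^2}\int_{\re\zeta=\re z\pm h/2}
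\frac{\Lambda(\zeta)\,d\zeta}{\sin^2(\pi(\zeta-z)/h)}.$$
The residue at the double pole $\zeta=z$ shows that the difference of these
two expressions is $\Lambda'(z)$. This proves (a), which provides the
extension and the claim on zeros and poles.

By \eqref{eq:Lambda}, $\Lambda(2\pi+iy)-\Lambda(iy)=\pi|y|$. Hence, for
real $\tau$,
$$\log S(2\pi+ih\tau)-\log S(ih\tau)=\pi\int_\R|\tau+t|\,\kappa(t)\,dt
=\log(2\cosh\pi\tau).$$
The last equality holds because both sides have second derivative
$2\pi\kappa(\tau)$ and are $\pi|\tau|+o(1)$ at infinity. This proves (b) on
the imaginary axis, hence everywhere.

Finally \eqref{eq:Lambda} gives
$\re\Lambda(x+iy)=(x-\pi)|y|/2+O(e^{-|y|})$. This proves (c) for
$0\leq x\leq2\pi$, and (a) extends it to all $x$.
\end{proof}

\subsection{The exact formula}

For $0\leq\theta\leq2\pi$, set $g_\theta(s)=S(\theta+is)/S(\theta-is)$. By
Lemma \ref{lem:S}, $g_\theta$ is meromorphic and has no pole in
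$\im s\leq0$. Since
$4\sin\frac{\theta+is}2\sin\frac{\theta-is}2=2\cosh s-2\cos\theta$,
property (a) gives
\begin{equation}\label{eq:shift}
g_\theta\bigl(s-\tfrac{ih}2\bigr)
=(2\cosh s-2\cos\theta)\,g_\theta\bigl(s+\tfrac{ih}2\bigr),\qquad
g_\theta\bigl(-\tfrac{ih}2\bigr)=2\sin\tfrac\theta2.
\end{equation}
Property (c) gives, for fixed $h$ and uniformly for bounded real $\tau$,
\begin{equation}\label{eq:growth}
|g_\theta(s+i\tau)|\sim e^{-\tau|s|/h}\qquad\text{as }s\to\pm\infty.
\end{equation}
For real $s$, the definition of $S$ and the evenness of $\kappa$ give
\begin{equation}\label{eq:real}
g_\theta(s)=\exp\Bigl(\frac ih\int_\R\kappa(t)\int_0^{s+ht}
\log(2\cosh\sigma-2\cos\theta)\,d\sigma\,dt\Bigr).
\end{equation}
In particular $|g_\theta|=1$ on $\R$.

\begin{prop}\label{prop:exact}
Identity \eqref{eq:exact} holds for $0\leq n\leq k/2$, the second integral
being understood as $\lim_{R\to\infty}\int_{-R}^R$.
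\end{prop}

\begin{proof}
We integrate
$$F(s)=\frac{g_\theta(s)}{2h\cosh(\pi s/h)}$$
clockwise around the rectangle $|\re s|\leq R$, $-\pi\leq\im s\leq0$. In
the lower half-plane, $F$ has at most simple poles, at the points
$s_m=-ih(m+\frac12)$, $m\geq0$. By \eqref{eq:shift},
$$-2i\pi\operatorname{Res}_{s_m}F=(-1)^mg_\theta(s_m)
=2\sin\frac\theta2\,\prod_{j=1}^m(2\cos\theta-2\cos jh).$$
This vanishes for $m\geq n$. So all the actual poles in the lower
half-plane lie inside the rectangle, and the contour integral equals $f_n$.

By \eqref{eq:growth}, the vertical sides contribute
$O(\int_0^\pi e^{(\tau-\pi)R/h}d\tau)=O(1/R)$. On the lower side we apply
(b) with $z=\theta-\pi-is$. As $\theta=nh$, we get
$$g_\theta(s-i\pi)=\frac{S(\theta+\pi+is)}{S(\theta-\pi-is)}
=2(-1)^n\cosh\frac{\pi(s-i\pi)}h\;g_{\theta+\pi}(s).$$
Thus $F(s-i\pi)=(-1)^ng_{\theta+\pi}(s)/h$, and \eqref{eq:exact} follows.
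\end{proof}

\subsection{The abelian term}

\begin{lem}\label{lem:ab}
There is a function $b_0$ with the properties stated in Theorem
\ref{theo:state} such that $\int_\R F(s)\,ds=b_0(\theta,h)+O(h^\infty)$,
uniformly for $\theta\in[0,\pi]$.
\end{lem}

\begin{proof}
For a polynomial $P(t)$, set
$$(T_hP)(t)=P(t)+\bigl(2\cosh(h(t-\tfrac i2))-2\cos\theta\bigr)P(t-i).$$
Apply the residue theorem to $P(s/h)F(s)$ on the strip $-h\leq\im s\leq0$,
where it decays exponentially by \eqref{eq:growth}. Using \eqref{eq:shift}
and putting $s=ht$, we obtain
\begin{equation}\label{eq:T}
\int_\R(T_hP)(t)\,\frac{g_\theta(ht)}{2\cosh\pi t}\,dt
=2\sin\frac\theta2\;P\bigl(-\tfrac i2\bigr).
\end{equation}
The operator $T_0$ is triangular on polynomials, with all diagonal entries
equal to $3-2\cos\theta\geq1$. So the equation $T_hP=1$ can be solved
recursively by a formal series $\sum_jh^{2j}P_j(t)$. Here
$P_0=(3-2\cos\theta)^{-1}$, and each $P_j$ is a polynomial in $t$,
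$\cos\theta$ and $(3-2\cos\theta)^{-1}$. For the truncated series
$P=\sum_{j<N}h^{2j}P_j$, Taylor's formula gives
$T_hP=1+O(h^{2N}e^{|t|})$, uniformly in $\theta$. Since $|g_\theta|=1$ on
$\R$, equation \eqref{eq:T} becomes
$$\int_\R F(s)\,ds=2\sin\frac\theta2\,\sum_{j<N}h^{2j}
P_j\bigl(-\tfrac i2\bigr)+O(h^{2N}).$$
By Borel's lemma, $\sum_jh^{2j}P_j(-\frac i2)$ is the Taylor series in $h$
of a smooth function of $(\cos\theta,h)$. We define $b_0$ as the product of
this function and $2\sin(\theta/2)$.
\end{proof}

This lemma is a form of Rozansky's loop expansion \cite{ro2}. Relation
\eqref{eq:T} is the analogue for integrals of a telescoping relation for
the sum \eqref{eq:habiro}, see \cite[Proposition 4.3]{cm1}.

\subsection{The irreducible term}

Fix $\chi\in C_c^\infty((\frac12,\frac32))$ equal to $1$ on
$[\frac34,\frac54]$. The next lemma localizes the second integral of
\eqref{eq:exact} near $\cC$. It takes care both of the ends of the real
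line and of the singularity of the phase at $(\theta,s)=(\pi,0)$.

\begin{lem}\label{lem:loc}
Uniformly for $\theta\in[0,\pi]$,
$$\int_\R\bigl(1-\chi(c(\theta,s))\bigr)\,g_{\theta+\pi}(s)\,ds
=O(h^\infty).$$
\end{lem}

\begin{proof}
Write $g=g_{\theta+\pi}$ and $c(s)=c(\theta,s)$, so that \eqref{eq:shift}
reads $g(s-\frac{ih}2)=c(s)\,g(s+\frac{ih}2)$. On the strip
$-h\leq\im s\leq0$, the function $g/\cosh$ is holomorphic, and it is
bounded by \eqref{eq:growth}. On the two boundary lines its modulus is at
most $4/\cos h\leq5$. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{eq:PL}
|g(s+i\tau)|\leq5e^{|s|}\qquad\text{for }s\in\R,\ -h\leq\tau\leq0.
\end{equation}

Let $\varepsilon=1/20$. For real $s$ and $|\tau|\leq\varepsilon$, we have
$|c(s+i\tau)-c(s)|\leq2\varepsilon\cosh s\leq(c(s)+2)/20$. So there is an
absolute constant $\delta>0$ such that
$$|c(s+i\tau)|\leq e^{-\delta(1+|s|)}\ \text{ if }c(s)\leq\tfrac34,\qquad
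|c(s+i\tau)|\geq e^{\delta(1+|s|)}\ \text{ if }c(s)\geq\tfrac54.$$
Note that $|s|\leq1$ in the first case. Starting from \eqref{eq:PL}, we
iterate the functional equation, downwards in the first case and upwards in
the second. This shows that $g$ has no pole, and that
\begin{equation}\label{eq:decay}
g(s+i\tau)=O\bigl(e^{|s|-\delta(1+|s|)|\tau|/h}\bigr)
\end{equation}
with an absolute constant, on each of the two regions
$$\{c(s)\leq\tfrac34,\ -\varepsilon\leq\tau\leq0\},\qquad
\{c(s)\geq\tfrac54,\ 0\leq\tau\leq\varepsilon\}.$$

Now $1-\chi(c(s))$ is a sum of two smooth functions, supported in
$\{c\leq\frac34\}$ and in $\{c\geq\frac54\}$. Let $\psi$ be either of them.
Each derivative of $\psi$ is bounded and supported in a bounded set,
uniformly in $\theta$. For $N\geq1$, put
$$\tilde\psi(s+i\tau)=\sum_{j=0}^N\psi^{(j)}(s)\frac{(i\tau)^j}{j!},
\qquad\text{so that}\quad
\bar\partial\tilde\psi=\psi^{(N+1)}(s)\frac{(i\tau)^N}{2\,N!}.$$
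Apply Stokes' formula to $\tilde\psi g$ on the rectangle $|s|\leq R$, with
$\tau$ in $[-\varepsilon,0]$ or $[0,\varepsilon]$ respectively, and let
$R\to\infty$. In the first case $\tilde\psi$ vanishes on the vertical
sides, and in the second case their contribution tends to $0$ by
\eqref{eq:growth}. By \eqref{eq:decay}, for small $h$ the side
$|\tau|=\varepsilon$ contributes $O(e^{-\delta\varepsilon/h})$, and the
interior contributes
$O(\int_0^\varepsilon\tau^Ne^{-\delta\tau/h}d\tau)$. Hence
$\int_\R\psi g\,ds=O(h^{N+1})$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theo:state}]
Let $0\leq n\leq k/2$. Since $(-1)^n=e^{\pm i\pi\theta/h}$, formula
\eqref{eq:real} gives, for either sign,
\begin{equation}\label{eq:phase}
(-1)^ng_{\theta+\pi}(s)=\exp\Bigl(\frac ih\int_\R
\Psi_\pm(\theta,s+ht)\,\kappa(t)\,dt\Bigr).
\end{equation}
Choose a smooth function $\eta$ which vanishes for $s\leq-\frac14$ and
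satisfies $\eta(s)+\eta(-s)=1$. The functions
$\chi_\pm=\chi(c)\,\eta(\pm s)$ are supported in $U_\pm$, and their sum is
$\chi(c)$.

Multiply $\Psi_\pm$ by a cutoff function which is supported in $U_\pm$,
equals $1$ near the support of $\chi_\pm$, and is even and $2\pi$-periodic
in $\theta$. As $\Psi_\pm=O(1+s^2)$ and $\kappa$ decays exponentially, this
changes the real integral in \eqref{eq:phase} by $O(h^\infty)$ on the
support of $\chi_\pm$. The modified integral is smooth in $(\theta,s,h)$
and even in $h$. So on that support it equals $\Psi_\pm+h^2R_\pm$, where
$R_\pm$ is smooth, real, and even and $2\pi$-periodic in $\theta$. Set
$$b_\pm=-\sgn\Bigl(\sin\frac\theta2\Bigr)\,\chi_\pm\,e^{ihR_\pm}.$$
These functions are smooth, because $\chi_\pm$ vanishes for $\theta$ near
$2\pi\Z$, and they have the stated properties. Proposition
\ref{prop:exact} and Lemmas \ref{lem:ab} and \ref{lem:loc} now give
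\eqref{eq:state} for $0\leq n\leq k/2$. Both sides change sign under
$n\mapsto-n$ and under $n\mapsto n+k$, so it holds for all $n$.
\end{proof}

\subsection{All slopes are regular}\label{sec:slopes}

It remains to check the condition $D\neq0$. Under the assumptions of
\cite{cm2}, this step is not needed.

\begin{prop}\label{prop:slopes}
The function $D=p\sinh s+q(1-4\cos\theta)$ has no zero on $\cC_{p/q}$.
\end{prop}

\begin{proof}
Let $(\theta,s)\in\cC_{p/q}$, $X=e^{i\theta/2q}$ and
$z=2\cos\theta=X^{2q}+X^{-2q}$. Then $z=1-2\cosh s$ lies in $[-2,-1]$, we
have $4\sinh^2s=(z-3)(z+1)$, and
\begin{equation}\label{eq:Apol}
X^p+X^{-p}=L+L^{-1}=-4-4\cos\theta\cosh s=z^2-z-4.
\end{equation}
Suppose that $D=0$. Then
\begin{equation}\label{eq:tangent}
p^2(z-3)(z+1)=4q^2(1-2z)^2.
\end{equation}
This excludes $z=-1$, since $q\neq0$, and $z=-2$, since $p^2\neq20q^2$. For
$-2<z<-1$ we have $(1-2z)^2-5(z-3)(z+1)=(8-z)(z+2)>0$, so
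\eqref{eq:tangent} gives $p^2>20q^2$.

In particular $|p|>4q$. So \eqref{eq:Apol} yields a monic equation with
integer coefficients for $X$ and for $X^{-1}$, and $z$ is an algebraic
integer. It is irrational because $-2<z<-1$. With $N=p^2-16q^2$, equation
\eqref{eq:tangent} reads
$$Nz^2-(N+p^2)z-(3p^2+4q^2)=0.$$
The left side must be $N$ times the minimal polynomial of $z$, which has
integer coefficients. So $N$ divides $p^2$ and $3p^2+4q^2$, hence $4q^2$.
This is impossible, since $N>4q^2>0$.
\end{proof}

\end{document}
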